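\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{theo*}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\gL{\Lambda}
\newcommand\gS{\Sigma}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cK{\mathcal K}
\newcommand\cQ{\mathcal Q}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\nto{\nrightarrow}
\newcommand\sm{\setminus}
\newcommand\whp{w.h.p.}
\newcommand\step[1]{\medskip\noindent\emph{#1}}

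\begin{document}

\title{Bootstrap percolation with random thresholds\\
has no critical point in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give the sites of $\Z^2$ independent, identically distributed thresholds, and
let a site become active when the number of its active neighbours reaches its
threshold. We prove that the influence of the boundary decays exponentially for
\emph{every} law under which the threshold $0$ and a threshold at least $4$ both
occur. Consequently the size of an avalanche has an exponential tail, and the
final density is an analytic function of the law.

In particular, the planar zero-temperature random-field Ising model in an
increasing field has no disorder-induced critical point. At every strength of
Gaussian disorder its hysteresis curve is analytic, and its largest avalanche on
the $N\times N$ torus has $O(\log N)$ spins. We also find the final size of
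bootstrap percolation with threshold $r\ge4$ on the superposition of the torus
and a sparse random graph. All its singularities come from the mean-field
equation of the random edges.
\end{abstract}

{\it MSC2020 subject classifications.} 60K35, 82C44, 05C80.

\section{Introduction}

In bootstrap percolation some vertices of a graph are active at the start, and
any other vertex becomes active, for good, once it has $r$ active neighbours.
The process is best known for its abrupt transition. On trees (Chalupa, Leath
and Reich \cite{CLR}), random regular graphs (Balogh and Pittel \cite{BP}) and
$G_{n,p}$ (Janson, {\L}uczak, Turova and Vallier \cite{JLTV}), a slight increase
of the initial set can produce a macroscopic increase of the final set.

With neuronal networks in mind, Turova and Vallier \cite{TV} asked what becomes
of this transition when local and random connections are present together. They
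treated the union of a ring and $G_{n,p}$, and proposed the corresponding graphs
$G^d_{n,p}$, $d>1$, as the next problem (see \cite{JKRS} for a related model).
Suppose that a fraction $x$ of the vertices is active. The random edges then
lower the thresholds by nearly independent Poisson variables with mean $npx$, so
the lattice performs bootstrap percolation with \emph{random thresholds}. The
basic question is whether this local process can have a transition of its own.

In the plane there are reasons to expect that it can. With threshold $2$, any
positive initial density activates all of $\Z^2$ (van Enter \cite{vE}), and
finite squares have a sharp threshold (Holroyd \cite{H}). If a few sites can
never be activated, the final density climbs from nearly $0$ to nearly $1$ within
a very short range of initial densities (Gravner and McDonald \cite{GM}; see
\cite{GS} for other random thresholds). The spiral model, whose rule also uses
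diagonal neighbours, has a true jump at a positive initial density (Toninelli and
Biroli \cite{TB}).

The same question has a long history in physics. The zero-temperature
random-field Ising model in a slowly increasing field, proposed by Sethna et
al.\ \cite{S} as a model of hysteresis, is bootstrap percolation with random
thresholds. In three dimensions simulations show a critical strength of the
disorder. At this strength there are avalanches of all sizes, and below it the
magnetization jumps. In two dimensions the existence of such a point has been
debated at least since \cite{PDS}. Spasojevi\'c, Jani\'cevi\'c and Kne\v zevi\'c
\cite{SJK} reported a critical disorder $0.54\pm0.02$ on the square lattice, while
the data of Hayden, Raju and Sethna \cite{HRS} on a Voronoi lattice are consistent
with the value zero. The rigorous study of these dynamics was begun by Ding, Yang
and Zhuang \cite{DYZ}, who located, for weak disorder, the field near which most
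spins flip.

We show that the square lattice has no such critical point: the correlation
length is finite for all values of the parameters. For the random-field Ising
model \emph{in equilibrium}, the absence of a jump is the theorem of Aizenman and
Wehr \cite{AW}, and exponential decay was proved thirty years later by Ding and
Xia \cite{DX} and by Aizenman, Harel and Peled \cite{AHP}. Those proofs compare
energies. They do not apply here, since the final state is only a local minimum
of the energy.

Our substitute is an observation on planar graphs. Two growing active regions may
help each other at many places, but two well-placed obstacles keep this help from
reaching a given target, because a third place would give a $K_{3,3}$ minor. If
the correlation length were infinite, there would be a chance to find such
obstacles at every scale. Large avalanches would then be additive, and one short
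piece of the boundary of a box would suffice to start one. As the box grows, this
would happen many times. We show that it can happen only a bounded number of
times on average.

Several ingredients are borrowed. We use the crossing theorem of
K\"ohler-Schindler and Tassion \cite{KT}. Our crossing estimate for oriented
barriers combines the lowest-crossing method of Russo, Seymour and Welsh
\cite{R,SW} with the argument of Bollob\'as and Riordan \cite{BR} that all paths
would otherwise be nearly square. Joining paths by a local change is familiar from
percolation on slabs \cite{NTW}. The covariance bound in the last step is in the
spirit of Chayes, Chayes, Fisher and Spencer \cite{CCFS}.

\section{Results}

\subsection{Notations}

Two sites of $\Z^2$ are adjacent if their $\ell^1$-distance is $1$, and
$*$-adjacent if their $\ell^\infty$-distance is $1$. Paths, circuits and clusters
refer to adjacency unless they carry a star. Distances and diameters are taken in
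$\ell^\infty$. We write $\partial S$ for the set of sites outside $S$ that are
adjacent to $S$, and we say that $S$ \emph{touches} $Y$ if it meets
$Y\cup\partial Y$. Put $\gL_t=[-t,t]^2\cap\Z^2$ and $\gL_t(z)=z+\gL_t$. A circuit
in an annulus always surrounds its hole. We omit integer parts, and \whp{} means
with probability tending to $1$.

A \emph{rule} is an increasing family of subsets of $\{\pm e_1,\pm e_2\}$. Rules
are ordered by inclusion. The sites carry independent rules with a common law
$\mu$, and a set $U$ \emph{activates} $x$ if $\{e:x+e\in U\}$ belongs to the rule
of $x$. The \emph{threshold} $T$ is the rule formed by the sets with at least $T$
elements. A \emph{seed} is a site with threshold $0$, and an \emph{obstacle} is a
site that no set activates. We call $\mu$ \emph{admissible} if
\begin{enumerate}
\item[(A1)] it is invariant under the symmetries of the square;
\item[(A2)] increasing functions of the rule have nonnegative covariance;
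\item[(A3)] seeds and obstacles both have positive probability.
\end{enumerate}
Conditions (A1) and (A2) hold for every law of thresholds.

For $A,\gL\subset\Z^2$, let $[A]_\gL$ be the smallest set that contains $A$ and
every site of $\gL$ that it activates. Define
\[
F_\gL=[\emptyset]_\gL,\qquad W_\gL=[\gL^c]_\gL,\qquad
D_\gL=(W_\gL\sm F_\gL)\cap\gL,\qquad D_\gL(A)=[A]_\gL\sm F_\gL .
\]
Thus $F_\gL$ and $W_\gL$ are the final active sets with inactive and with active
boundary, $D_\gL$ is the set where they disagree, and $D_\gL(A)$ is the
\emph{avalanche} caused by activating $A$. The \emph{final density} is
$\theta(\mu)=\P(0\in F_{\Z^2})$.

\subsection{Results}

We first recall the result on \emph{polluted} bootstrap percolation, where a site
is a seed with probability $q$, an obstacle with probability $\beta$, and has
threshold $2$ otherwise.

\begin{theo*}[\cite{GM}]
There are $c,C>0$ such that, as $q,\beta\to0$, the final density tends to $1$ if
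$\beta<cq^2$ and to $0$ if $\beta>Cq^2$.
\end{theo*}

Our main theorem shows that this change, however steep, involves no singularity
at positive values of $q$ and $\beta$.

\begin{theo}\label{T1}
Let $\mu$ be admissible. There are $c,C>0$ such that the following hold.
\begin{enumerate}
\item[\rm(i)] $\P(0\in D_{\gL_n})\le Ce^{-cn}$ for all $n$.
\item[\rm(ii)] $\P\bigl(|D_{\Z^2}(\{0\})|\ge k\bigr)\le Ce^{-ck}$ for all $k$.
\item[\rm(iii)] On the set of laws with the same support as $\mu$, the function
$\theta$ is real-analytic near $\mu$.
\end{enumerate}
The same is true for every law of thresholds with $\P(T=0)>0$ and $\P(T\ge4)>0$.
\end{theo}

\begin{rem}
Seeds are necessary. If each site has threshold $1$ with the critical probability
of site percolation, and is an obstacle otherwise, then (i) and (ii) fail.
\end{rem}

Next consider the random-field Ising model on the torus $(\Z/N\Z)^2$. The sites
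carry independent Gaussian fields $\eta_x$ with mean $0$ and variance $\sigma^2$.
All spins start at $-1$, and an external field $b$ increases from $-\infty$ to
$\infty$. The spin at $x$ turns to $+1$ as soon as the sum of the neighbouring
spins plus $\eta_x+b$ is nonnegative. The spins that turn at the same value of $b$
form an avalanche.

\begin{theo}\label{T2}
As $N\to\infty$, the average spin converges in probability to a real-analytic
function of $(b,\sigma)\in\mathbb R\times(0,\infty)$. For every $\sigma>0$ there
is $C(\sigma)$ such that \whp{} no avalanche, at any value of $b$, has more than
$C(\sigma)\log N$ spins.
\end{theo}

Finally we return to the graph $G^2_{n,p}$ of \cite{TV}, the union of the torus
on $n=N^2$ vertices and $G_{n,p}$. Let the vertices be initially active
independently with probability $q$, and let $A^*$ be the final number of active
vertices for the threshold $r$. Write $\psi(q,y)$ for the final density on $\Z^2$
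when $T=0$ with probability $q$, and $T=\max(r-\mathrm{Po}(y),0)$ otherwise.

\begin{theo}\label{T3}
Fix $r\ge4$ and $\lambda>0$, and let $p=\lambda/n$. The function $\psi$ is
real-analytic on $(0,1)\times(0,\infty)$. Let $x(q)$ be the least positive root
of
\begin{equation}\label{mf}
\psi(q,\lambda x)=x,
\end{equation}
and let $\cQ$ be the set of $q\in(0,1)$ for which \eqref{mf} has a multiple root.
Then $\cQ$ has no accumulation point in $(0,1)$. On $(0,1)\sm\cQ$ the function
$x(q)$ is analytic, and $A^*/n\to x(q)$ in probability.
\end{theo}

So the local connections shape the function $\psi$, but an abrupt transition can
occur only at a tangency in \eqref{mf}, which is the mechanism of the random
graph.

\section{Discussion on higher dimensions}

Planarity is essential in Lemmas \ref{gates} and \ref{seal}. In the plane two
fronts meet at points, which finitely many obstacles can block. In three
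dimensions they meet along curves, and the number of obstacles needed should grow
with the scale. This agrees with the prediction of \cite{S} that Theorem \ref{T2}
fails for $d\ge3$ and small $\sigma$. We do not prove that prediction.

Three questions are also left in the plane. Our proof is by contradiction and
gives no bound on the correlation length, which is expected to grow very fast as
$\sigma\to0$ \cite{HRS}. It uses obstacles made of a single site, so it does not
cover laws whose largest threshold is $3$, nor $G^2_{n,p}$ with $r\le3$. Finally,
we do not know whether Theorem \ref{T1} holds when one adds random edges of
bounded length that may cross each other.

\section{Proofs}

Until Section \ref{s:main} the law $\mu$ is admissible, and $\beta>0$ is the
probability of an obstacle. By (A2) and independence, any two increasing events,
and any two decreasing events, are positively correlated. We call this the FKG
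inequality. It implies the square-root trick: if the union of a bounded number of
increasing (or of decreasing) events holds \whp{}, then so does one of them.

\subsection{A finite-size reformulation}

The following facts are seen by activating the sites one at a time.
\begin{enumerate}
\item[(E1)] If $\gL\subset\gL'$, then $F_\gL\subset F_{\gL'}\subset
W_{\gL'}\subset W_\gL$. Hence $D_{\gL'}\cap\gL\subset D_\gL$.
\item[(E2)] Each site of $D_\gL(A)$ is joined to $A$ by a path in $D_\gL(A)$. In
particular, an avalanche does not cross a circuit of $F_\gL$.
\item[(E3)] Each cluster $U$ of $F_\gL$ activates itself, that is, $F_U=U$.
\end{enumerate}

Tile $\Z^2$ by the \emph{blocks} $\gL_n(z)$, $z\in(2n+1)\Z^2$. Suppose that each
block is declared bad or good according to the rules in $\gL_{10n}(z)$. By the
Peierls argument there is an absolute constant $\delta>0$ with the following
property. If each block is bad with probability less than $\delta$, then the
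$*$-component of bad blocks at a given place has more than $k$ blocks with
probability at most $e^{-k}$. We fix this $\delta$.

\begin{lem}\label{crit}
If\/ $\P(D_{\gL_{10n}}\cap\gL_n\ne\emptyset)<\delta$ for some $n\ge1$, then
{\rm(i)--(iii)} of Theorem \ref{T1} hold.
\end{lem}

\begin{proof}
Call $\gL_n(z)$ bad if it meets $D_{\gL_{10n}(z)}$. If $0\in D_{\gL_t}$, then a
path in $D_{\gL_t}$ joins $0$ to the boundary. By (E1), all blocks that it visits
are bad, except near the boundary. This gives (i). The avalanche
$D_{\Z^2}(\{0\})$ is connected, and every block $\gL_n(z)$ that it visits is bad
unless $0\in\gL_{10n}(z)$. This gives (ii).

For (iii) we argue as in \cite{K}. Let $\cK$ be the component of bad blocks at
the origin, possibly empty. On a good block, $F_{\Z^2}$ agrees with
$F_{\gL_{10n}(z)}$. Inside $\cK$ it is determined by the rules there and by its
values on the surrounding good blocks. So the event $\{\cK=K,\ 0\in F_{\Z^2}\}$
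depends on at most $C(|K|+1)$ rules. Its probability is a polynomial in the
weights of $\mu$, of at most that degree and with nonnegative coefficients. If
each weight is multiplied by a complex number of modulus at most $1+\eps$, this
polynomial has modulus at most $(1+\eps)^{C(|K|+1)}\P(\cK=K)$. For small $\eps$
these bounds are summable over $K$. The hypothesis persists for laws near $\mu$,
and for them the sum of the polynomials is $\theta$.
\end{proof}

We therefore assume, aiming at a contradiction, that
\begin{equation}\label{star}
\P(D_{\gL_t}\cap\gL_n\ne\emptyset)\ge\delta\qquad
\text{for all $n\ge1$ and $n\le t\le10n$.}
\end{equation}

\subsubsection{Locally determined sites}

A finite set $B$ is \emph{inert} if $B^c$ activates no site of $B$. Unions of
finitely many inert sets are inert. Let $\cG_n=\bigcup_zF_{\gL_n(z)}$, and let
$\cH_n$ be the union of all inert sets that fit in a translate of $\gL_n$. The
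first set is an increasing function of the rules, and the second a decreasing
one. Both grow with $n$, and whether they contain $x$ depends only on the rules
in $\gL_{2n}(x)$. Put
\begin{align*}
g(n)&=\P(\cG_n\text{ contains a circuit in }\gL_{2n}\sm\gL_n),\\
h(n)&=\P(\cH_n\text{ contains a $*$-circuit in }\gL_{2n}\sm\gL_n).
\end{align*}
By (E2) and \eqref{star} we have $g(n)\le1-\delta$.

\begin{theo*}[Theorem 1 of \cite{KT}]
For each $\rho\ge1$ there is an increasing homeomorphism $\Psi_\rho$ of $[0,1]$
with the following property. Take a positively associated bond percolation on
$\Z^2$ that is invariant under all lattice symmetries, and let $\pi(a,b)$ be the
probability of a left-right crossing of $[-a,a]\times[-b,b]$. Then
$\pi(\rho n,n)\ge\Psi_\rho(\pi(n,\rho n))$ for all $n\ge1$.
\end{theo*}

\begin{lem}\label{rsw}
Let $n\to\infty$ along a sequence, and fix $K\ge1$ and $0<a<b$.
\begin{enumerate}
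\item[\rm(i)] Consider the probability that $\cG_n\cap\gL_{Kn}$ contains a path of
diameter $n/K$. If it is bounded away from $0$, or tends to $1$, then the same
holds for the probability that $\cG_n$ contains a circuit in
$\gL_{bn}\sm\gL_{an}$. This is also true for $\cH_n$, with $*$-paths and
$*$-circuits.
\item[\rm(ii)] If $g(n)\to0$, then \whp{} all clusters of $\cG_n$ that meet
$\gL_{Kn}$ have diameter less than $n/K$, and $F_{\gL_{Kn}}\subset\cG_n$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Apply the theorem to the edges with both ends in $\cG_n$, or, on the dual
lattice, to the sides of the unit squares centred in $\cH_n$. For small $\eps$, a
path of diameter $n/K$ crosses in the short direction one of boundedly many
rectangles of size $\eps n\times3\eps n$. The union bound, or the square-root
trick, gives the hypothesis of the theorem. By FKG, boundedly many long crossings
combine into a circuit.

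(ii) The first claim follows from (i), for every $K$. By (E3), the clusters of
$\cG_n$ activate themselves. If $\cG_n$ activates $x$ and the clusters adjacent to
$x$ lie in $\gL_n(x)$, then $x\in F_{\gL_n(x)}\subset\cG_n$. So \whp{} $\cG_n$
contains every site of $\gL_{Kn}$ that it activates.
\end{proof}

\subsubsection{Explorations}

An \emph{exploration} is a random finite set $\gS$, together with the rules in
$\gS$ and possibly some further finite data, none of which changes when rules
outside $\gS$ are decreased. It may be defined only on an event, which must then
persist as well. The basic example is the cluster of a connected set $A$ in
$[A]_\gL$, since it is activated without help from other sites. Given the value
of an exploration, the rules outside $\gS$ have the product law conditioned on a
decreasing event. By FKG,
\begin{equation}\label{markov}
\P(\cE\mid\text{value of the exploration})\ge\P(\cE)
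\end{equation}
for every decreasing event $\cE$ that depends only on the rules outside $\gS$.

\subsection{Two obstacles stop cooperation}

\begin{lem}\label{gates}
Let $S$ and $S'$ be disjoint connected sets that do not touch the connected set
$Y$. There are sets $P\supset Y$ and $X_0$, disjoint from $S\cup S'$ and
determined by $(S,S',Y)$, such that
\[
\partial P\subset S\cup S'\cup X_0,\qquad |X_0|\le2,
\]
each site of $X_0$ is adjacent to both $S$ and $S'$, and no site of $P$ is
adjacent to both.
\end{lem}

\begin{proof}
Let $X$ consist of the sites outside $S\cup S'$ that are adjacent to both sets.
Let $P$ be the cluster of $Y$ in the complement of $S\cup S'\cup X$, and let
$X_0=X\cap\partial P$. Three sites of $X_0$ would form, with $S$, $S'$ and $P$, a
$K_{3,3}$ minor of $\Z^2$.
\end{proof}

We call the sites of $X_0$ \emph{gates}. Notice that
$\partial Y\subset P\cup X_0$.

\subsubsection{Floods and barriers}

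A \emph{background} $G$ is the union of the sets $F_\gL$ over a fixed family of
boxes, for example $G=\cG_n$. It activates each of its sites, and it does not
change when a site outside it is made an obstacle. The \emph{flood} from $A$ in a
set $R$ is the smallest $S\supset A$ that contains every site of $R$ adjacent to
$S$ and activated by $S\cup G$. We write $A\nto Y$ if this flood does not touch
$Y$. This is a decreasing event.

Each step of an oriented self-avoiding path in the dual lattice has a site on its
left and a site on its right. The path is a \emph{barrier} if no left site $y$ is
activated by $G$ together with the right sites of the steps that have $y$ on their
left. Subpaths of barriers are barriers. Translations and rotations map barriers
to barriers, and so do reflections if we also reverse the path.

We identify a rectangle $R$ with the union of the unit squares centred at its
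sites. A \emph{crossing} of $R$ is a self-avoiding dual path that has its ends on
the boundary and its other vertices in the interior. It divides $R$ into a
connected right part and a connected left part. An arc of the boundary, used as a
source $A$, stands for the sites along it inside $R$. Used as a target $Y$, it
stands for the sites along it outside $R$.

\begin{lem}\label{flood}
Consider floods in a rectangle $R$.
\begin{enumerate}
\item[\rm(i)] For disjoint arcs $A$ and $Y$, we have $A\nto Y$ if and only if a
barrier crosses $R$ with $A$ on its right and $Y$ on its left. The barrier can be
chosen, as a function of the flood, with all its right sites in the flood.
\item[\rm(ii)] For disjoint connected sources $A,A'$ and connected targets $Y,Y'$,
\begin{align}
\P(A\nto Y\cup Y')&\ge\P(A\nto Y)\,\P(A\nto Y'),\label{targets}\\
\P(A\cup A'\nto Y)&\ge\beta^2\,\P(A\nto Y)\,\P(A'\nto Y).\label{sources}
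\end{align}
\item[\rm(iii)] Suppose that $F_R\subset G$ and that the flood from the whole
boundary does not touch a box $Y\subset R$. Then an inert subset of $R$ contains a
$*$-circuit around $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The flood cannot leave the right part of a crossing barrier. Conversely,
suppose that the flood $S$ does not touch $Y$. Orient the dual edges between $S$
and $R\sm S$ so that $S$ is on their right. In- and out-degrees agree at interior
vertices. On one of the two boundary arcs between $Y$ and $A$ there is one more
start than end, and on the other one more end than start. So these edges contain
a crossing from the first arc to the second, and it is a barrier.

(ii) The first inequality is FKG. For the second, suppose that $A\nto Y$ and
$A'\nto Y$. Let $S$ be the flood from $A$ in $R\sm A'$, and let $S'$ be the flood
from $A'$ in $R\sm(S\cup\partial S)$. Apply Lemma \ref{gates}, and turn the gates
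that lie in $R$ into obstacles. These sites are not in $G$, since otherwise they
would belong to $S$. Hence $G$, $S$, $S'$ and the gates do not change, and the
resulting set of configurations has probability at least
$\beta^2\P(A\nto Y,\,A'\nto Y)$.

In these configurations the flood from $A\cup A'$ does not enter $P\cup X_0$.
Indeed, the first site of $P$ to be flooded would have its flooded neighbours all
in $S$ or all in $S'$, and so it would belong to that set. Now use FKG.

(iii) Let $S$ be the flood. The set $R\sm(S\cup F_R)$ is inert. It contains
$R\cap\partial S$, which separates $Y$ from the boundary.
\end{proof}

\subsubsection{Sealing next to an explored cluster}

An inert $*$-circuit stops every avalanche, but it cannot pass through an active
cluster. The next lemma shows that the pieces of such a circuit can be attached
to the cluster at a bounded cost.

\begin{lem}\label{seal}
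Let $\gL$ be finite, let $A\subset\gL^c$, and let $Z$ be disjoint from $A$. Put
$U=[A]_{\gL\sm Z}$, and let $\gS\supset A$ be a union of clusters of $U$. Suppose
that $\gS$ is the set of an exploration whose data include $Z$, and condition on
its value. Let $Y$ be connected and disjoint from $Z$. Let $Q_1,\dots,Q_j$ be
disjoint finite sets that avoid $Z$ and do not touch $Y$. Assume that
\begin{enumerate}
\item[\rm(a)] $Z$ has at most $s$ clusters;
\item[\rm(b)] at most $m$ clusters of $\gS\sm Y$ touch $Q_1\cup\dots\cup Q_j$;
\item[\rm(c)] for each $i$, under the product law, $Q_i$ contains with probability
at least $c$ an inert set that meets every path from $Z$ to $Y$.
\end{enumerate}
Then $[A\cup Z]_\gL\cap Y=U\cap Y$ with conditional probability at least
$1-(1-c\beta^{2sm})^j$.
\end{lem}

\begin{proof}
Fix $i$ and put $X=Q_i\cap\partial\gS$. Call $B\subset Q_i\sm(\gS\cup X)$ a
\emph{screen} if $(B\cup X)^c$ activates no site of $B$, and $B\cup X\cup\gS$ meets
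every path from $Z$ to $Y$. If $B_0$ is an inert set as in (c), then
$B_0\sm(\gS\cup X)$ is a screen, because its sites have no neighbours in $\gS$. So
under the product law a screen exists with probability at least $c$. This event
does not involve the rules in $\gS\cup X$.

Given a screen $B$, call a path \emph{permitted} if it avoids $\gS$ and steps into
$B$ only from $B\cup X$. Every permitted path from $Z$ to $Y$ meets $X$. Fix a
minimal set $X_B\subset X$ that meets all these paths. Let $V^-$ be the set of
sites reached from $Z$ by permitted paths that avoid $X_B$. Let $V^+$ consist of
$Y$ and the sites from which $Y$ is reached by such paths. The sets $V^-$, $V^+$
and $\gS\sm Y$ are disjoint, $V^+$ is connected, and $V^-$ has at most $s$
clusters. By minimality each site of $X_B$ is adjacent to $V^-$ and to $V^+$. It
is also adjacent to one of the $m$ clusters in (b). As there is no $K_{3,3}$
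minor, $|X_B|\le2sm$.

Let $\cE_i$ be the event that, for some screen $B$, all sites of $X_B$ are
obstacles. Under the product law the events $\cE_i$ are independent and have
probability at least $c\beta^{2sm}$. They are decreasing and depend only on rules
outside $\gS$. By \eqref{markov}, it remains to show that $\cE_i$ implies the
conclusion.

The set $U$ avoids $X$, as $\gS$ is a union of its clusters. It therefore avoids
$B$, since the first active site of $B$ needs an active neighbour in $X$. Now
activate $Z$, and call the sites of $[A\cup Z]_\gL\sm U$ new. Each new site outside
$Z$ has an earlier new neighbour. For a site of $B$ this neighbour can be chosen
in $B\cup X$. So each new site is reached from $Z$ by a permitted path of new
sites. Such a path avoids the obstacles in $X_B$, and hence does not reach $Y$.
\end{proof}

\subsection{Inert circuits occur at every scale}

\begin{prop}\label{PA}
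There is no sequence $n\to\infty$ along which $g(n)\to0$ and $h(Kn)\to0$ for every
integer $K\ge1$.
\end{prop}

\begin{proof}
Suppose that there is one. We use the background $G=\cG_n$, and Lemma
\ref{rsw}(ii) applies. Pass to a subsequence along which, for all rational
$w,v>0$, the probability that a barrier crosses a rectangle of width $wn$ and
height $vn$ from left to right has a limit $f(w,v)$. Put
\[
\rho=\sup\{w/v:\ f(w,v)>0\}.
\]
Call an event \emph{possible} if its probability does not tend to $0$. Whenever we
find a possible event, we pass to a subsequence on which its probability is
bounded below. Coordinates of rectangles refer to the dual lattice.

\step{Step 1: $f(w,v)>0$ whenever $w<\min(v,2)$. In particular $\rho\ge1$.}

Let $\cB_L$ be the event that a barrier for the background $\cG_L$ joins the two
boundaries of the annulus $\gL_{3L}\sm\gL_L$. It depends only on the rules in
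$\gL_{10L}$. We claim that $\P(\cB_L)\ge\delta$ for all $L$.

Otherwise the Peierls estimate shows that long barriers for $\cG_L$ are
exponentially rare. For some $k$, with probability at least $1/2$, no closed
barrier surrounds $\gL_k$. By FKG, with positive probability this holds and all
sites of $\gL_k$ are seeds. On this event the cluster of $\gL_k$ in $F_{\gL_n}$
leaves $\gL_{n/2}$ for all large $n$, since otherwise its outer boundary would be
such a closed barrier. This contradicts Lemma \ref{rsw}(ii).

On $\cB_n$ there is a barrier in $\gL_{4n}$ whose diameter is any prescribed number
between $wn$ and $\min(v,2)n$. It contains a crossing of one of boundedly many
translated or rotated copies of the $wn\times vn$ rectangle. Step 1 follows.

\step{Step 2: $\rho\le2$.}

Suppose that $f(w,v)>0$ with $w>2v$. Let $R$ be a square of side $wn$, and let $Y$
be the concentric square of side $(w-2v)n/2$. For each side $A$ of $R$ the event
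$A\nto Y$ is possible. By \eqref{sources}, it is possible that the flood from the
whole boundary does not touch $Y$. Since $F_R\subset G$ \whp{}, Lemmas
\ref{flood}(iii) and \ref{rsw}(i) give $h(Kn)\not\to0$ for an integer $K>w$. This
is a contradiction.

\step{Step 3: the shape of barriers.}

Fix $K,\eps>0$, and a horizontal or vertical line $\ell$ of the dual lattice, which
may depend on $n$. We claim that \whp{} every barrier in $\gL_{Kn}$ has the
following two properties.
\begin{enumerate}
\item[(S1)] Its width is at most $\rho$ times its height plus $\eps n$, and the same
holds with width and height exchanged.
\item[(S2)] Suppose that one end $e$ lies on $\ell$, and that the other vertices lie
strictly on one side of $\ell$, within distance $t$ from it. Then their
displacement from $e$ parallel to $\ell$ is at most $\rho t/2+\eps n$.
\end{enumerate}
A barrier violating (S1) contains a crossing of one of boundedly many rectangles
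with $w/v>\rho$. So (S1) holds \whp{}, for all $K$ and $\eps$.

For (S2), we may assume that $\ell$ is the horizontal axis, and that the barrier
lies above it and goes too far to the left. Choose multiples $u$ and $v$ of
$\eps n/20$ with $e_1-\eps n/20\le u<e_1$ and $t<v\le t+\eps n/20$. Put
$d=\rho v/2+\eps n/2$ and $R=[u-d,u+d]\times[0,v]$. There are boundedly many such
rectangles. Follow the barrier from $e$ until it first reaches the left side of
$R$. It contains a crossing of $R$ between the left side and either $e$ or the
right side. This crossing separates the top side $A^+$ from the left half $A^-$ of
the bottom side.

So if a failure of (S2) is possible, then in some fixed $R$ either $A^+\nto A^-$ or
$A^-\nto A^+$ is possible. By reflection the same holds for the right half of the
bottom side. By \eqref{targets} or \eqref{sources}, and Lemma \ref{flood}(i), a
barrier between the vertical sides of $R$ is possible. Since $2d=\rho v+\eps n$,
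this contradicts (S1) with $\eps/2$ in place of $\eps$.

\step{Step 4: $\rho=1$.}

Suppose that $f(w,v)>0$ with $w>v$, and let $R=[0,wn]\times[0,vn]$. The event that
the flood from the bottom does not touch the top is possible. By rotation, so is
an upward barrier crossing the square at the right end of $R$. Let $A^-$ and $A^+$
be the parts of the bottom and top sides of $R$ to the left of the middle of this
square. They have length $(w-v/2)n$.

Suppose first that such a barrier ending in the right half of the top of the
square is possible. It keeps the flood from the right side away from $A^+$. By
\eqref{sources}, it is possible that the flood from the bottom and right sides
together does not touch $A^+$. Otherwise, rotating the square by $\pi$, we see
that a downward barrier ending in the right half of its bottom is possible. By
\eqref{targets}, it is then possible that the flood from $A^-$ touches neither the
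top nor the right side.

In both cases Lemma \ref{flood}(i) gives a barrier that crosses $R$ from the left
side and ends on a horizontal side at distance at least $(w-v/2)n$ from the left
side. By (S2), $w-v/2\le\rho v/2$. Taking the supremum gives
$\rho\le(\rho+1)/2$, so $\rho=1$.

\step{Step 5: extension of a barrier.}

Let $\eps=10^{-3}$ and $R=[0,n]\times[0,1.09n]$. Let $S$ be the flood from the bottom
side, and let $\gS$ be the union of $S$ and the clusters of $G$ that touch $S$.
Decreasing the rules outside $\gS$ changes neither $G\cap\gS$, by (E3), nor $S$. So
$(\gS,S)$ is an exploration on the event that $\gS$ is finite.

By Step 1, it is possible that $S$ stays below the height $(1+\eps)n$. On this
event let $\gamma$ be the left-to-right barrier given by Lemma \ref{flood}(i). We
discard events of vanishing probability, and record three consequences.

First, a cluster of $G$ that touches $S$ and lies in $R$ is part of $S$. Since the
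clusters of $G$ are small, $\gS\sm S$ lies within distance $\eps n$ of the bottom or
the vertical sides of $R$.

Second, by (S1) the height of $\gamma$ is at least $(1-\eps)n$. So $\gamma$ has a
vertex at height at most $2\eps n$. By (S2), both its ends have height at most
$(\frac12+3\eps)n$.

Third, let $z$ be the first vertex of $\gamma$ at height $(1-\eps)n$. Apply (S2) to
the part of $\gamma$ up to $z$. At its start, (S2) shows that this part has width
at least $(1-10\eps)n$. At $z$, it shows that this part stays within horizontal
distance $(\frac12+\eps)n$ of $z$. Hence $|z_1-n/2|\le12\eps n$. Follow $\gamma$
from $z$ up to distance $n/100$. By (S1) this piece has width at least $n/200$. Let
$\kappa$ be its subpath between a leftmost and a rightmost vertex.

All these are properties of the exploration. Fix a value that has them. Let $\cS$
be the family of dual paths in
\[
V=[z_1-n/3,\,z_1+n/3]\times[0.9n,\,1.09n]
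\]
that join $\gamma$ and the top side of $R$, in either direction, and meet them only
at their ends. We claim that, under the product law, $\cS$ contains a barrier with
probability at least a constant $c>0$. Reflect $\kappa$ repeatedly in the vertical
lines through its ends. The copies form a curve that runs along the whole strip of
heights within $n/100$ of $z_2$. By Step 1, with probability bounded below an
upward barrier crosses $[z_1-n/8,z_1+n/8]\times[0.9n,1.09n]$. It must meet one of at
most $52$ copies of $\kappa$. Take the most likely copy, and map it back to $\kappa$
by a horizontal translation or a reflection. The image of the barrier lies in $V$
and contains a member of $\cS$. This proves the claim.

Let $\bar S\supset S$ be the part of $R$ on the right of $\gamma$. A path
$\tau\in\cS$ divides $R\sm\bar S$ into two parts. Let $S'$ be the part on its right.
Let $Y$ be the portion above the height $0.55n$ of the vertical side on the left of
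$\tau$. Lemma \ref{gates} applies to $(\bar S,S',Y)$. The gates in $R$ are left sites
of $\gamma$, so they lie in $\partial\gS$.

Let $G'\subset G$ be the background computed with obstacles on $\gS\cup\partial\gS$.
Let $\cE$ be the event that some $\tau\in\cS$ satisfies the barrier condition for
$G'$ at all its left sites outside $\gS\cup\partial\gS$, and has obstacles at its
gates in $R$. The first requirement does not involve the rules in
$\gS\cup\partial\gS$. So $\cE$ has probability at least $c\beta^2$ under the product
law, and by \eqref{markov} also under the conditional law.

Under the conditional law $G\sm\gS=G'$. On $\cE$, the flood from $\bar S\cup S'$ does
not enter the set $P$ of Lemma \ref{gates}. Indeed, a site of $P\cap R$ adjacent to
$\bar S$ is protected by $\gamma$. A site of $P\cap R$ adjacent to $S'$ is a left site
of $\tau$. It does not touch $S$, and it is far from $\gS\sm S$, so it is protected
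by $\tau$.

The set $\bar S\cup S'$ contains the bottom side and the vertical side opposite to
$Y$. By Lemma \ref{flood}(i), it is therefore possible that a barrier crosses $R$
between the top side and a point of a vertical side at height at most $0.55n$. Its
vertical displacement is at least $0.54n$, which contradicts (S2) with $t=n$ and
$\rho=1$.
\end{proof}

\begin{prop}\label{PB}
Under \eqref{star}, $\liminf h(n)>0$. Hence, for fixed $0<a<b$ and all large $n$,
the annulus $\gL_{bn}\sm\gL_{an}$ contains an inert set with a $*$-circuit with
probability at least $c(a,b)>0$.
\end{prop}

\begin{proof}
Suppose that $h(n)\to0$ along a sequence, and fix $K\ge100$. Let $u_n$ be the
probability that the cluster of $\gL_{n/K}$ in $[\gL_{n/K}]_{\gL_n}$ stays inside
$\gL_{n/10}$. Take $R=\gL_{n/4}$ with the background $F_R$, and cut its boundary
into a bounded number $k$ of arcs of length at most $n/K$. Each arc $A$ satisfies
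$\P(A\nto\gL_{n/10})\ge u_n$. By \eqref{sources} and Lemma \ref{flood}(iii), with
probability at least $(\beta^2u_n)^k$ the set $\cH_n\cap R$ contains a $*$-circuit
around $\gL_{n/10}$. By Lemma \ref{rsw}(i), $u_n\to0$.

Choose $cK^2$ sites $z\in\gL_{n/2}$ with disjoint boxes $\gL_{4n/K}(z)$.
Independently, with probability $g(n/K)$ each, the annuli
$\gL_{2n/K}(z)\sm\gL_{n/K}(z)$ contain circuits of $\cG_{n/K}$. By (E2), activating
the hole of such an annulus changes nothing outside the circuit. As $u_n\to0$, the
set $F_{\gL_{2n}}$ contains a path of diameter $n/20$ with probability at least
\[
1-\bigl(1-g(n/K)\bigr)^{cK^2}-o(1).
\]
On the other hand, $g\le1-\delta$ and Lemma \ref{rsw}(i) show that this probability
is bounded away from $1$, by an amount independent of $K$. Hence
$\limsup_ng(n/K)\to0$ as $K\to\infty$.

Now let $n'=n/K_n$, where $K_n\to\infty$ slowly enough. Then $g(n')\to0$, and \whp{}
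$\cH_n\cap\gL_n$ has no $*$-path of diameter $n'$. So $h(Kn')\to0$ for every $K$,
contrary to Proposition \ref{PA}. The last claim follows from Lemma \ref{rsw}(i),
applied to $\cH_{\eps n}$ with a small $\eps$.
\end{proof}

\subsection{Large avalanches are additive}

\begin{cor}\label{local}
Assume \eqref{star}, and fix $s$, $m$ and $\eps>0$. In the setting of Lemma
\ref{seal}, suppose that $Z$ is the union of at most $s$ connected sets of diameter
$o(n)$, at distance at least $\eps n$ from $Y$. Suppose also that at most $m$
clusters of $\gS\sm Y$ reach distance $\eps n/2$ from $Y$. Then
$[A\cup Z]_\gL\cap Y=U\cap Y$ with conditional probability $1-o(1)$, uniformly in
the value of the exploration.
\end{cor}

\begin{proof}
Pick a site $z_a$ in each of the connected sets. Let $t$ run over the large powers
of $10$ that exceed their diameters and are less than $\eps n/10$. Discard $t$ if
two of the sites $z_a$ are at a distance in $(t,4t]$. At most $s^2$ values are
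discarded, so the number of those left tends to infinity. Let $Q_t$ be the union of
the annuli $\gL_{3t}(z_a)\sm\gL_{2t}(z_a)$. The distance from a site of $Q_t$ to the
nearest $z_a$ lies in $(t,3t]$, so the sets $Q_t$ are disjoint and avoid $Z$. By
Proposition \ref{PB} and FKG, they satisfy (c) of Lemma \ref{seal} with the
constant $c(2,3)^s$.
\end{proof}

For an annulus $Q\subset\gL$, let $M_\gL(Q)$ be the number of clusters of
$F_\gL\cap Q$ that join the two boundaries of $Q$.

\begin{prop}\label{add}
Assume \eqref{star}, fix $k$, and let $n\to\infty$ along a sequence. Let
$\gL=\gL_t$ with $3n\le t\le10n$, and cut the circuit $\gL_{t+1}\sm\gL_t$ into
consecutive arcs $A_1,\dots,A_k$. Suppose that for each $\eps>0$ the family of
random variables $M_\gL(\gL_{y+\eps n}\sm\gL_y)$, $n\le y\le(3-\eps)n$, is tight.
Then
\[
\P\bigl(D_\gL\text{ meets }\gL_n,\text{ but no }D_\gL(A_i)\text{ meets }
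\gL_{2n}\bigr)\to0 .
\]
\end{prop}

\begin{proof}
Write $F=F_\gL$ and $y_j=2n-(j-1)n/k$. Let $A=A_1\cup\dots\cup A_j$ and
$A'=A_{j+1}$. It suffices to show that, with probability $1-o(1)$, if $D_\gL(A)$
and $D_\gL(A')$ both avoid $\gL_{y_j}$, then $D_\gL(A\cup A')$ avoids
$Y=\gL_{y_{j+1}}$. Put
\[
S=D_\gL(A),\qquad
S'=[F\cup A']_{\gL\sm(S\cup\partial S)}\sm F\ \subset\ D_\gL(A').
\]
These sets are connected and disjoint. We work on the event that they do not touch
$Y'=\gL_{y_j-1}$. Apply Lemma \ref{gates} to $(S,S',Y')$, and let $Z$ be the set of
gates in $\gL\sm F$. Put $U=[A\cup A']_{\gL\sm Z}$. This set contains
$F\cup S\cup S'$.

We have $U\cap P\subset F$. Indeed, start from $F\cup S\cup S'$, and consider the
first further site of $P$ to become active. If it is adjacent to $S$, it is
activated by $F\cup S$, and so belongs to $S$. Otherwise it is activated by
$F\cup S'$, and so belongs to $S'$. Both cases are impossible.

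Let $\gS$ be the cluster of $A\cup A'$ in $U$. It contains $S$, $S'$ and every cluster
of $F$ that it touches. Decreasing the rules outside $\gS$ therefore leaves
unchanged, in turn, $F\cap\gS$, $S$, $S'$, $Z$ and $\gS$. So we have an exploration.

The set $Z$ has at most two sites, at distance at least $\eps n$ from $Y$, where
$\eps=1/(2k)$. If $\gS$ avoids $Y$, then $\gS\sm Y$ is connected. Otherwise each
cluster of $\gS\sm Y$ is adjacent to $Y$. Since $\gS\cap Y'\subset F$, the number of
those that reach distance $\eps n/2$ from $Y$ is at most $M_\gL(Q)$, where $Q$ is the
annulus of that width around $Y$. This number is tight. By Corollary \ref{local},
except on an event of probability $o(1)$,
\[
[A\cup A']_\gL\cap Y\ \subset\ [A\cup A'\cup Z]_\gL\cap Y\ =\ U\cap Y\ \subset\ F.
\qedhere
\]
\end{proof}

\subsection{Active circuits occur at every scale}

\begin{prop}\label{PC}
Under \eqref{star}, $\liminf g(n)>0$. Hence, for fixed $0<a<b$, all large $n$ and
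$Q=\gL_{bn}\sm\gL_{an}$, the set $F_Q$ contains a circuit of the annulus with
probability at least $c'(a,b)>0$. Moreover, for all $\gL\supset Q$ and $j\ge2$,
\begin{equation}\label{tight}
\P(M_\gL(Q)\ge j)\le\bigl(1-c'(a,b)\bigr)^j .
\end{equation}
\end{prop}

\begin{proof}
Let $\varphi(n)$ be the probability that $F_{\gL_{40n}}$ contains a circuit around
$\gL_n$. We have $\varphi(n)\ge g(n)$, and $\varphi(n)>0$ because there are seeds. By
Lemma \ref{rsw}(i), the first claim will follow from $\inf\varphi>0$. Suppose that
this fails. Then there is a sequence along which
\begin{equation}\label{record}
\varphi(n)=\min_{n'\le n}\varphi(n')\to0 .
\end{equation}
Along it $g(n)\to0$. By Lemma \ref{rsw}(ii), the tightness assumption of Proposition
\ref{add} holds at any fixed multiple of the scale $n$, since the variables there
vanish \whp{} We use the background $\cG_n$ and the event $\cB_n$ from Step 1 of
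Proposition \ref{PA}.

\step{Step 1: $\P(\cB_n)$ is bounded away from $1$.}

Suppose that $\P(\cB_n)\to1$ along a subsequence. By the square-root trick and
symmetry, \whp{} a barrier crosses a rectangle of width $2n$ and height $6n+1$ from
left to right. By the same trick and a diagonal argument, we may also require that
its ends lie in two prescribed intervals of length $o(n)$. Reflect this event
repeatedly in the vertical sides. We obtain \whp{} a chain of boundedly many
left-to-right barriers, in rectangles with disjoint interiors, each of which starts
in the interval where the previous one ends.

Place the chain across $\gL=\gL_{30n}$, between the heights $-29n$ and $-22n$, and
join its pieces along the intervals. Let $Z$ be the set of sites of $\gL$ within
distance $2$ of the intervals. Let $A$ be the bottom side of the circuit around
$\gL$, and put $U=[A]_{\gL\sm Z}$. Each left site of the chain in $\gL\sm Z$ belongs
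to just one barrier. Since $F_\gL\subset\cG_n$ \whp{}, the cluster $\gS$ of $A$ in $U$
stays below the chain \whp{} Also $U\sm\gS\subset F_\gL$. Corollary \ref{local}, with
$m=1$, shows that \whp{} $D_\gL(A)$ avoids $\gL_{20n}$. The same holds for the other
three sides. By Proposition \ref{add}, \whp{} $D_\gL$ avoids $\gL_{10n}$. This
contradicts \eqref{star}.

\step{Step 2: small circuits grow into large ones.}

Fix a large $k$ and put $L=200n/k$. Apply Proposition \ref{add} at the scale $5n$,
with $\gL=\gL_{15n}$ and $k$ arcs of equal length. By \eqref{star}, for large $n$ one
of the arcs causes an avalanche of diameter at least $5n$ with probability at least
$\delta/(2k)$. So, for each site $z$, the increasing event
\[
\cR_z=\{\text{the cluster of $\gL_L(z)$ in $[\gL_L(z)]_{\gL_{31n}(z)}$ leaves }
\gL_{4n}(z)\}
\]
has probability at least $\delta/(2k)$. Choose $ck^2$ sites $z$ such that the boxes
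$\gL_{40L}(z)$ are disjoint and lie in $\gL_n$. Let $\cC_z$ be the event that
$F_{\gL_{40L}(z)}$ contains a circuit around $\gL_L(z)$. These events are independent
and have probability $\varphi(L)$, which tends to $0$ by Lemma \ref{rsw}(ii).

On $\cC_z\cap\cR_z$, by (E2), a path of $F_{\gL_{40n}}$ crosses $\gL_{3n}\sm\gL_n$. If
$F_{\gL_{40n}}$ has no circuit in this annulus, then an inactive $*$-path crosses it
too. An interface between active and inactive sites then joins the two boundaries,
and this interface is a barrier. So $\cC_z\cap\cR_z\cap\cB_n^c$ implies the event that
defines $\varphi(n)$. By FKG, Step 1 and inclusion--exclusion,
\[
\varphi(n)\ \ge\ ck^2\,\varphi(L)\,\frac{\delta}{2k}\,\P(\cB_n^c)-(ck^2)^2\varphi(L)^2
\ \ge\ 2\varphi(L)
\]
if $k$, and then $n$, is large enough. This contradicts \eqref{record} and proves
the first claim. The second follows from Lemma \ref{rsw}(i), applied to
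$\cG_{\eps n}$.

\step{Step 3: proof of \eqref{tight}.}

If $M_\gL(Q)\ge j\ge2$, then at least $j$ distinct $*$-clusters of $Q\sm F_\gL$ cross
$Q$. Let $I$ be one of them. Its neighbours in $Q\sm I$ belong to $F_\gL$, so $Q\sm I$
activates no site of $I$. The rules in $I$ alone thus guarantee that $F_Q$ avoids
$I$, and hence that $F_Q$ has no circuit in the annulus. So the latter event occurs
$j$ times disjointly. By the van den Berg--Kesten--Reimer inequality \cite{Re}, in a
finite product space this has probability at most the $j$th power of the
probability of the event.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{s:main}

We now derive a contradiction from \eqref{star}. Fix a large $k$ and let $n$ be large
in terms of $k$. No constant below depends on $k$ or $n$. Put
\[
Y=\gL_{2n},\qquad L=50n/k,\qquad t_i=4n+10Li,\qquad F_i=F_{\gL_{t_i}},
\qquad 0\le i\le k/500 .
\]
Let $\gS_i$ be the union of the clusters of $F_i$ that meet $Y$. Let $M_i$ be the
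number of clusters of $\gS_i\sm Y$ that touch $\gL_{3n}^c$. Each of them crosses
$\gL_{3n}\sm\gL_{2n}$, so by \eqref{tight} there is a constant $m$ with
$\P(M_i>m)\le\delta/4$. We count the events
\[
\cE_i=\{M_i\le m,\ F_{i+1}\cap Y\ne F_i\cap Y\},\qquad 0\le i<k/500 .
\]

\subsubsection{Upper bound}

The set $\gS_i$, with the data $\gS_0\subset\dots\subset\gS_i$, is an exploration. It
determines $M_0,\dots,M_i$ and $\cE_0,\dots,\cE_{i-1}$. Apply Lemma \ref{seal} with
$\gL=\gL_{t_i}$, $A=\emptyset$, $Z=\gL^c$ and the single set $Q_1=\gL_{4n}\sm\gL_{3n}$.
By Proposition \ref{PB}, if $M_i\le m$, then with conditional probability at least
$c_1=c(3,4)\beta^{2m}$ we have $W_{\gL_{t_i}}\cap Y=F_i\cap Y$. In that case no
$\cE_{i'}$ with $i'\ge i$ occurs.

Use this at the first index with $M_i\le m$ after each occurrence. Given $j$
occurrences, the probability of a further one is at most $1-c_1$. Therefore
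\begin{equation}\label{upper}
\sum_i\P(\cE_i)\le1/c_1 .
\end{equation}

\subsubsection{Lower bound}

Fix $i$ and let $\gL=\gL_{t_i+5L}$. Cut the circuit around $\gL$ into $k$ arcs of equal
length, which lies between $L/2$ and $L$. For each arc $A$ choose $z_A\in A$, and put
\begin{align*}
\cI_A&=\{M_i\le m,\ [A]_\gL\cap Y\ne F_i\cap Y\},\\
\cC_A&=\{F_{\gL_{3L}(z_A)}\text{ contains a circuit around }\gL_L(z_A)\}.
\end{align*}
Proposition \ref{add} applies because of \eqref{tight}. With \eqref{star} it gives
$\P(\bigcup_A\cI_A)\ge\delta/2$. By Proposition \ref{PC}, the common probability $\pi$
of the events $\cC_A$ is at least $c'(1,3)$.

The box $\gL_{3L}(z_A)$ lies in $\gL_{t_{i+1}}\sm\gL_{t_i}$. On $\cC_A$, by (E2),
activating $A$ has no effect on $F_{i+1}\cap Y$. Hence $\cI_A\cap\cC_A\subset\cE_i$.
Given the rules in $\gL_{t_i}$, the events $\cE_i$, $\cI_A$ and $\cC_A$ are increasing,
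and $\cC_A$ still has probability $\pi$. By FKG,
\[
\P(\cE_i\cap\cC_A)=\P\bigl((\cE_i\cup\cI_A)\cap\cC_A\bigr)
\ge\pi\,\P(\cE_i)+\pi\,\P(\cI_A\sm\cE_i).
\]
Put $\xi=\sum_A(\mathbf 1_{\cC_A}-\pi)$. Each summand is independent of the family
formed by all but a bounded number of the others, so $\E\xi^4\le Ck^2$. Summing over
$A$ and using H\"older's inequality, we get
\[
\pi\bigl(\delta/2-\P(\cE_i)\bigr)\ \le\ \E[\xi\mathbf 1_{\cE_i}]
\ \le\ C^{1/4}\sqrt k\;\P(\cE_i)^{3/4}.
\]
Thus $\P(\cE_i)\ge c_2k^{-2/3}$ for each $i$, and $\sum_i\P(\cE_i)\ge c_3k^{1/3}$. For
large $k$ this contradicts \eqref{upper}.

So \eqref{star} is false. By (E1) and Lemma \ref{crit}, the theorem holds for every
admissible law.

It remains to consider a law of thresholds with $\P(T=0)>0$ and $\P(T\ge4)>0$. A site
with threshold $4$ becomes active only after all its neighbours. Turning all such
sites into obstacles therefore changes the final state of no other site, and it
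gives an admissible law. The final state of a site with threshold $4$ is determined
by those of its neighbours in the modified process. Hence (i) holds for the
original law. By (E1) and a union bound, so does the hypothesis of Lemma
\ref{crit}, whose proof does not use admissibility. \hfill$\Box$

\subsection{Proofs of Theorems \ref{T2} and \ref{T3}}

On a large torus the final state of a vertex $v$ lies between its states in
$F_{\gL_t(v)}$ and $W_{\gL_t(v)}$. For fixed $t$ these form finitely dependent fields.
So by Theorem \ref{T1}(i) the final fraction of active vertices converges in
probability to $\theta(\mu)$. This remains true if the law of the rules only
converges to $\mu$, or if $o(N^2)$ rules are altered.

\begin{proof}[Proof of Theorem \ref{T2}]
The spins equal to $+1$ at the field $b$ form the final active set for the thresholds
\[
T_x=\min\{j\ge0:\ 2j-4+\eta_x+b\ge0\},
\]
where a threshold above $4$ is an obstacle. All six rules have positive
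probabilities, which are analytic in $(b,\sigma)$. The limit of the average spin is
$2\theta-1$, and it is analytic by Theorem \ref{T1}(iii).

Fix $\sigma$, and mark the field by a superscript. For each $b\in[-\infty,\infty]$
the hypothesis of Lemma \ref{crit} holds for some $n$; at $b=\pm\infty$ this is
trivial. By continuity, $b$ has a neighbourhood $[b^-,b^+]$ in $[-\infty,\infty]$ with
\[
\P\bigl(W^{b^+}_{\gL_{10n}}\sm F^{b^-}_{\gL_{10n}}\text{ meets }\gL_n\bigr)<\delta .
\]
Cover the torus by blocks, and call a block bad if the translate of this event
occurs. All spins that turn at fields in $(b^-,b^+]$ lie in bad blocks. By the
Peierls estimate, \whp{} all components of bad blocks have size $O(\log N)$. By
compactness, finitely many such intervals cover all fields. Almost surely every
avalanche is started by a single spin and is thus connected. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
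The function $\psi$ is analytic by Theorem \ref{T1}(iii). We have $q\le\psi<1$, since
two adjacent sites with threshold $r$ form an inert set. Adding independent seeds
gives $\partial\psi/\partial q\ge(1-\psi)/(1-q)>0$. So the solution set of \eqref{mf}
is locally the graph of an analytic function $q=q(x)$, and the multiple roots are
the zeros of $q'(x)$. These zeros are isolated. Otherwise \eqref{mf} would hold, for
one $q$, on an interval, and hence for all $x>0$, contrary to $\psi<1$. The solution
set over a compact interval of values of $q$ is compact. Hence $\cQ$ has no
accumulation point in $(0,1)$. For $q\notin\cQ$ all roots are simple. The least root
is then locally analytic, and $\psi(q,\lambda x)-x$ changes sign there from positive
to negative.

We reveal the random edges as in \cite{JLTV,TV}. At each step one unused active
vertex is used, and gives a mark to each of its neighbours in $G_{n,p}$. Marks given
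to used vertices play no role. We may therefore take the numbers of marks after $t$
steps to be independent $\mathrm{Bin}(t,p)$ variables, defined for all $t$. Let
$\cA(t)$ be the final active set on the torus when each threshold is lowered by the
number of marks. Then
\[
A^*=\min\{t:\ |\cA(t)|=t\}.
\]
A mark must be ignored if its random edge coincides with a lattice edge, but the
number of such edges is bounded in probability. By the observation at the start of
this subsection, $|\cA(xn)|/n\to\psi(q,\lambda x)$ in probability for each $x>0$. By
monotonicity the convergence is uniform on $[q/2,1]$. Moreover $|\cA(0)|>qn/2$ \whp{}
The change of sign at $x(q)$ now gives $A^*/n\to x(q)$ in probability.
\end{proof}

\end{document}
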